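\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}^3}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\SU}{\mathrm{SU}(2)}
\newcommand{\SO}{\mathrm{SO}(3)}
\newcommand{\tr}{\operatorname{tr}}

\title{Dense mapping class group orbits on $\PSL(2,\C)$-characters.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\rho$ be a representation of a closed surface group of genus $g\geq2$ in $\PSL(2,\C)$ which does not lift to $\mathrm{SL}(2,\C)$ and sends every simple closed curve to a loxodromic element. We prove that the mapping class group orbit of $\rho$ is dense in its component of the character variety if and only if the infimum of the energies of $\rho$-equivariant maps is zero. Otherwise the orbit is nowhere dense, and this infimum is at least a positive constant depending only on $g$. The characters of small energy form a dense open set on which the action is ergodic.
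\end{abstract}

\tableofcontents

\section*{Introduction}

Let $\Gamma$ be the fundamental group of a closed oriented surface $S$ of genus $g\geq 2$. The mapping class group acts ergodically on the components of the character variety of $\Gamma$ in a compact connected group \cite{Gol97,PX}, and Ghazouani proved that it does so for $\mathrm{Aff}(\C)$ \cite{Gha}. For $\PSL(2,\C)$ the character variety has two components, according to whether a representation lifts to $\mathrm{SL}(2,\C)$ \cite{Gol88}. The action is proper on quasi-Fuchsian space, so no orbit is dense in the liftable component. We study the other component, denoted by $\chi$, on which the action is expected to be ergodic.

Ergodicity says nothing about a given orbit. Goldman asks for necessary and sufficient conditions for an individual orbit to be dense \cite[\S 2.5]{Gol06}, and an analogue of Ratner's theorem is asked for in \cite{Gha}. For $\SU$ this is the subject of the work of Previte and Xia \cite{PrX}. We answer Goldman's question for the \emph{totally loxodromic} characters in $\chi$, those which send every essential simple closed curve to an element with trace outside $[-2,2]$. They form the complement of countably many real hypersurfaces.

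The answer involves two notions. The \emph{energy} $e(\rho)$ is the infimum of the Dirichlet energies of $\rho$-equivariant maps $\tilde S\to\HH$, taken over all maps and all conformal structures on $S$ (see \cite{GW}). It vanishes for the representations in $\SU$ and in $\mathrm{Aff}(\C)$. A pants decomposition is \emph{$\delta$-unitary} for $\rho$ if, on each pair of pants, the triple of boundary traces of a lift of $\rho$ is at distance less than $\delta$ from the set of unitary triples
$$\mathcal T=\{(x,y,z)\in[-2,2]^3 \mid x^2+y^2+z^2-xyz\leq4\}.$$

\begin{theorem}\label{main}
For every $g\geq2$ there is $\delta>0$ such that, for every totally loxodromic $\rho\in\chi$, the following are equivalent.
\begin{enumerate}
\item The mapping class group orbit of $\rho$ is dense in $\chi$.
\item This orbit is dense in some non-empty open set.
\item $e(\rho)=0$.
\item $e(\rho)<\delta$.
\item Some pants decomposition is $\delta$-unitary for $\rho$.
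\end{enumerate}
\end{theorem}

The last condition is a finite test on $3g-3$ traces. It places no restriction on the twist parameters, so the characters which pass it may be arbitrarily far from the unitary locus.

\begin{theorem}\label{ergodic}
For the same $\delta$, the invariant set $\{e<\delta\}$ is open and dense in $\chi$, and the action on it is ergodic. In particular the action on $\chi$ is ergodic if and only if $e=0$ almost everywhere.
\end{theorem}

We do not prove that the closed nowhere dense set $\{e\geq\delta\}$ has measure zero, so ergodicity on the whole of $\chi$ is not established here.

For $\PSL(2,\R)$, March\'e and Wolff \cite{MW} reduced ergodicity to the existence of a non-hyperbolic simple curve; see \cite{BFS,Lin,Wan} for recent progress. The complex dynamics has mostly been studied on the boundary of quasi-Fuchsian space \cite{SS}, and for the one-holed torus and the four-holed sphere \cite{Bow,CL,RR}.

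The proof relies on \emph{Klein handles}: one-holed tori whose generators are sent to half-turns about two axes meeting orthogonally.

\begin{itemize}
\item A sequence of characters whose energies tend to zero degenerates to unitary pieces joined by arbitrarily long necks. Non-liftability forces a Klein handle to appear (Sections \ref{unitary} and \ref{reduction}).
\item Mapping classes move an approximate Klein handle freely in $\HH$, and the handle can be used to pull in the necks (Section \ref{handle}). That the dynamics is non-discrete near a Klein handle was discovered by Rebelo and Roeder \cite{RR}.
\item Near a character whose image is the Klein four-group, mapping classes approximate a large group of affine maps. This produces an open set $W$ on which the dynamics is understood (Section \ref{local}).
\item Every invariant open set contains characters of small energy. This uses complex twist flows and the branch points of least area surfaces (Section \ref{open}).
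\end{itemize}

\medskip
\noindent The following notation is used throughout.
\begin{itemize}
\item $G=\mathrm{SL}(2,\C)$, and $o\in\HH$ is the point fixed by $\SU$.
\item $\mathbf e_1,\mathbf e_2,\mathbf e_3=\mathbf e_1\mathbf e_2$ are the quaternion units, seen both in $\SU$ and as a basis of $\mathfrak{sl}_2$. They generate the Klein four-group $V\subset\SO$.
\item $\Mod(Y)$ is the mapping class group of $Y$, fixing the boundary pointwise.
\item A \emph{handle} is an embedded one-holed torus. A \emph{curve} is an essential simple closed curve.
\item Limits of sets are Hausdorff limits on compact subsets. They exist after extracting a subsequence.
\end{itemize}

\section{The non-liftable character variety.}

\subsection{Structure of the variety.}

Let $S^\circ$ be $S$ minus an open disc, with standard generators $a_1,b_1,\dots,a_g,b_g$, and put
$$M=\Big\{(A_1,B_1,\dots,A_g,B_g)\in G^{2g}\ \Big|\ \prod[A_i,B_i]=-I\Big\}\Big/G .$$
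All these tuples are irreducible. The space $M$ is a connected complex manifold of dimension $6g-6$ \cite{Hit}, and $\Mod(S^\circ)$ preserves Goldman's holomorphic symplectic form on it. The variety $\chi$ is the quotient of $M$ by the finite group of sign changes. We draw curves in $S^\circ$, so that their traces are functions on $M$, and we pass freely between $M$ and $\chi$. Null sets are those of the Lebesgue class.

By gluing pairs of pants, the traces of the curves of a pants decomposition can be prescribed freely outside a hypersurface. Hence the trace of a curve is not constant, and almost every character is totally loxodromic. We call $\rho$ \emph{generic} if no curve has trace $\pm2$ and no pair of pants is reducible. This excludes countably many complex hypersurfaces.

\subsection{Twists.}

Suppose that $\tr\rho(c)\neq\pm2$. Regluing along $c$ by the element of the centralizer of $\rho(c)$ with eigenvalues $w^{\pm1}$ gives a character $\rho_w$. We call $\{\rho_w\}_{w\in\C^*}$ the \emph{twist orbit} of $\rho$ along $c$. It is an orbit of the Hamiltonian flow of $\tr c$, and for the Hamiltonian flow of the complex length of $c$ the time is a fixed multiple of $\log w$ \cite{Gol86}. The Dehn twist $\tau_c$ corresponds to taking for $w$ an eigenvalue of $\rho(c)$.

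\begin{lemma}\label{cyclic}
Let $\mu_n\to\mu$, with $|\mu_n|\neq1=|\mu|$, and let $L\subset \C^*$ be a limit of the groups $\mu_n^{\Z}$. Then $L$ is a closed subgroup containing elements of every modulus. It equals $\C^*$ if $\mu$ is not a root of unity, or if $\mu_n=e^{s_n}$ with $s_n\to0$ and $\mathrm{Re}\,s_n=o(\mathrm{Im}\,s_n)$.
\end{lemma}

\begin{proof}
The first assertion holds because $0\neq\log|\mu_n|\to0$. In the two special cases $L$ also contains the unit circle.
\end{proof}

\begin{lemma}\label{laurent}
If $\rho$ is generic and the curves $c,d$ intersect essentially, then $\tr d$ is a non-constant Laurent polynomial on the twist orbit of $\rho$ along $c$.
\end{lemma}

\begin{proof}
Let $k$ be the intersection number. In suitable eigenbases of $\rho(c)$ at the crossings, $\rho_w(d)=\prod_{l=1}^kP_l\,\mathrm{diag}(w,w^{-1})$, where the $P_l$ are the holonomies of the arcs of $d\setminus c$. The coefficient of $w^k$ in the trace is $\prod (P_l)_{11}$.

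Suppose that $(P_l)_{11}=0$. If the arc returns to the side of $c$ that it left, its holonomy preserves an eigenline of $\rho(c)$. If it joins the two sides, its holonomy sends one eigenline to the other. In both cases the pair of pants spanned by $c$ and the arc is reducible.
\end{proof}

We shall twice use the orbit theorem \cite{Sus}: the orbits of a family of local flows are immersed submanifolds, and they are preserved by the flows of all vector fields in the real Lie algebra generated by the family.

\subsection{Energy and almost unitary pants.}

For $X$ in Teichm\"uller space, let $E(X,\rho)$ be the energy of the unique equivariant harmonic map. It is continuous in $(X,\rho)$, and it is proper in $\rho$, locally uniformly in $X$ \cite{Don,Hit}. We have $e(\rho)=\inf_XE(X,\rho)$. Let $u(\rho)$ be the infimum of those $\delta$ for which $\rho$ has a $\delta$-unitary pants decomposition. The functions $e$ and $u$ are invariant and upper semicontinuous, and they vanish on unitary characters.

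\begin{lemma}\label{pants}
\begin{enumerate}
\item If $e(\rho_n)\to0$, then $u(\rho_n)\to0$.
\item If the trace triples of pairs $(P_n,Q_n)\in G^2$ approach $\mathcal T$, then after conjugation a subsequence converges in $\SU^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. Choose hyperbolic surfaces $X_n$ with $E(X_n,\rho_n)\to0$, and Bers pants decompositions on them. Each pair of pants has standard generators represented by based loops of bounded length in the thick part. There the Bochner inequality bounds the differential of the harmonic map by $CE(X_n,\rho_n)^{1/2}$. So the two generators move a common point of $\HH$ by $o(1)$, and their trace triple approaches $\mathcal T$.

2. A reducible pair can be conjugated arbitrarily close to a diagonal one, so we may assume that the pairs are irreducible. They are then conjugate to $\left(\begin{smallmatrix}s&1\\0&1/s\end{smallmatrix}\right)$, $\left(\begin{smallmatrix}t&0\\r&1/t\end{smallmatrix}\right)$, with $s^{\pm1},t^{\pm1},r$ bounded. A limit pair has the character of a unitary pair, so the closure of its conjugacy class contains that unitary pair. A diagonal argument concludes.
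\end{proof}

\section{Unitary characters.}\label{unitary}

\begin{proposition}\label{kill}
Let $\Sigma$ be a closed surface of genus $h\geq2$. The orbit closure of any representation $\sigma:\pi_1\Sigma\to\SO$ contains a representation which is trivial on some curve.
\end{proposition}

\begin{lemma}\label{involution}
Let $T$ be a handle. The closure of any $\Mod(T)$-orbit in $\SO^2$ contains a pair $(A,B)$ with $A^2=1$.
\end{lemma}

\begin{proof}
Suppose that the closure $\mathcal C$ contains no such pair. If $(A,B)\in\mathcal C$, each $BA^k$ is conjugate to the first entry of a pair of $\mathcal C$. Lifting to $\SU$, we have $\tr(BA^k)=r\cos(k\alpha+\beta)$, where $0\leq r\leq2$ and $r=2$ only if the lifts commute. If $A$ has order $n\leq\infty$ in $\SO$, then
$$\inf_k|\tr BA^k|\leq r\sin(\pi/2n).$$
Half-turns are the elements of trace zero. By compactness, the orders of the first entries are therefore bounded on $\mathcal C$.

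Take $A$ of maximal order $n$. An element of order at most $n$ with non-zero trace has $|\tr|\geq2\sin(\pi/2n)$, so $r=2$. Then $A$ and $B$ generate a finite cyclic group, and the Euclidean algorithm yields a pair whose first entry is $1$. This is a contradiction.
\end{proof}

For finite reflection groups, the next lemma follows from a theorem of Lewis and Reiner \cite{LR}.

\begin{lemma}\label{hurwitz}
Let $r_1,\dots,r_m$ be orthogonal reflections of $\R^3$ with product $1$. The closure of the orbit of this tuple under the Hurwitz action of the braid group contains a tuple with two equal consecutive entries.
\end{lemma}

\begin{proof}
Suppose not, and let $\mathcal C$ be a minimal closed invariant subset of the closure. Fix a unit vector $\xi$ and call $\langle y,\xi\rangle$ the height of $y$. Put $y_i=r_1\cdots r_i\,\xi$, so that $y_0=y_m=\xi$. Choose the tuple in $\mathcal C$ which maximizes the sum of the heights of the $y_i$.

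Suppose that the $y_i$ are not all equal to $\xi$, and let $y_i$ be the first one of minimal height. Let $s,s'$ be the conjugates of $r_i,r_{i+1}$ by $r_1\cdots r_i$. Then $y_{i-1}=sy_i$ and $y_{i+1}=s'y_i$, and $R=s's$ is a rotation of order $n\in[2,\infty]$. The three points lie on a circle around the axis of $R$, on which the height is not constant.

The powers of the $i$-th elementary braid replace $y_i$ by the points $R^ky_i$ and fix the other $y_j$. By maximality, $y_i$ is at angle at most $\pi/n$ from the top of the circle. Hence so is $y_{i+1}$, and $y_{i-1}$ is at angle strictly less than $\pi/n$. This is impossible, since $y_{i+1}=Ry_{i-1}$.

So all the $r_i$ fix $\xi$. This condition is closed and invariant, hence holds on all of $\mathcal C$. As $\xi$ was arbitrary, we have a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{kill}]
By Lemma \ref{involution} we may assume that all $\sigma(a_i)$ are half-turns. Cutting along the $a_i$ leaves a sphere with $2h\geq4$ holes, whose holonomies are half-turns $t_1,\dots,t_{2h}$ with product $1$. Apply Lemma \ref{hurwitz} to the reflections $-t_i$. We get curves surrounding two holes whose holonomy is arbitrarily close to $1$. There are finitely many curves up to mapping classes, and we conclude by compactness.
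\end{proof}

\section{Moving a Klein handle.}\label{handle}

A \emph{Klein pair} is a pair $(A,B)\in G^2$ with $[A,B]=-I$. Klein pairs form a single conjugacy class $\mathcal K\simeq\PSL(2,\C)$, that of $(\mathbf e_1,\mathbf e_2)$. The axes of $e_1=A$, $e_2=B$ and $e_3=AB$ meet orthogonally at a point, the \emph{center} of the pair.

\subsection{The handle alone.}

\begin{proposition}\label{mobile}
Let $(A_n,B_n)$ be representations of a handle $T$ which converge to a Klein pair and send all non-separating curves to loxodromic elements. Then every limit $\Lambda$ of their $\Mod(T)$-orbits in $G^2$ is equal to $\mathcal K$.
\end{proposition}

\begin{proof}
The commutator is constant on orbits, so $\Lambda\subset\mathcal K$. After extraction, $[A_n,B_n]=-\exp(\epsilon_n\xi^{(n)})$ with $0<\epsilon_n\to0$ and $\xi^{(n)}\to\xi\neq0$. Writing $\xi=\sum\xi_ie_i$ defines three holomorphic functions $\xi_i$ on $\mathcal K$, and $\sum\xi_i^2$ is constant. Let $\partial_i$ be the holomorphic vector field on $\mathcal K$ whose flow conjugates a pair by $\exp(se_i)$. Then $\partial_1\xi_2=2\xi_3=-\partial_2\xi_1$, $\partial_1\xi_1=0$ and $[\partial_1,\partial_2]=2\partial_3$, and cyclically.

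\smallskip\noindent\emph{Step 1: limits of Dehn twists.} The identity $\tr(A^{-1}[A,B])=\tr A$ shows that, on bounded parts of the $n$-th orbit,
\begin{equation}\label{trace}
\tr A=\tfrac12\epsilon_n\tr(A\xi^{(n)})+O(\epsilon_n^2).
\end{equation}
Along a sequence converging to a point of $\Lambda$ we thus have $\tr A=-\epsilon_n(\xi_1+o(1))$, and so $A^4=\exp\big(2\epsilon_n(\xi_1e_1+o(1))\big)$. The twist $\tau_a^{4k}$ replaces $B$ by $BA^{4k}$. For a Klein pair, replacing $B$ by $B\exp(2se_1)$ is the same as conjugating the pair by $\exp(-se_1)$. The curves $b$ and $ab$ behave in the same way, up to sign. Letting $k\epsilon_n$ converge gives (a) below, and Lemma \ref{cyclic} gives (b) and (c).
\begin{enumerate}
\item[(a)] $\Lambda$ is invariant under the real flows of the fields $\xi_i\partial_i$.
\item[(b)] The center of a point of $\Lambda$ can be moved by any distance along any of its three axes, staying in $\Lambda$.
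\item[(c)] If $\xi_i\in\R^*$ at a point of $\Lambda$, then $\Lambda$ contains the complex $\partial_i$-orbit of this point.
\end{enumerate}

\noindent\emph{Step 2: an open orbit.} Let $\Omega\subset\mathcal K$ be the set where the $\xi_i^2$ are distinct and at least two of them are not real. The map $(\xi_1,\xi_2,\xi_3)$ is a submersion to a quadric, whose projections to the coordinate planes are finite. So the complement of $\Omega$ has real codimension two, and $\Omega$ is dense and connected.

For a polynomial $h(\xi_1,\xi_2,\xi_3)$ put $X_h=\sum(\partial h/\partial\xi_i)\,\partial_i$. One has $[X_h,X_k]=X_{X_hk}$, and applying $X_{\xi_1^2}$ twice to $\xi_2^2-\xi_3^2$ multiplies it by $-64\xi_1^2$. Hence the real Lie algebra generated by the fields in (a) contains $X_h$ for
$$h=P(\xi_1^2)(\xi_2^2-\xi_3^2),\qquad P\in\R[t].$$
A real polynomial can have any complex jet at a non-real point. At a point of $\Omega$ where $\xi_1^2\notin\R$, choosing $P(\xi_1^2)=0$ shows that the values of these fields fill $\C\partial_1$. The same holds for the other indices. Near each point of $\Omega$, the orbit of the flows (a) is therefore tangent to two of the line fields $\C\partial_i$, and by taking brackets to the third. So these orbits are open, and $\Omega$ lies in a single one. It remains to see that $\Lambda$ meets $\Omega$.

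\smallskip\noindent\emph{Step 3: reaching $\Omega$.} By (b), the distance from the center to any other given point can be decreased. The center map is proper, so it sends $\Lambda$ onto $\HH$. Now $\sum|\xi_i|^2$ is the squared norm of $\xi$ seen from the center, so it is unbounded on $\Lambda$. Take a point of $\Lambda$ where $\sum|\xi_i|^2>|\sum\xi_i^2|$. Up to permuting indices, $\xi_1\notin i\R$ and $(\xi_2,\xi_3)\neq0$.

The flow of $\partial_1$ at time $s$ multiplies $\xi_2\pm i\xi_3$ by $e^{\mp2is}$. If $\xi_1$ is not real, then along the flow (a) one of these two numbers spirals to infinity while the other tends to zero, and $\xi_2$ takes a non-zero real value. Permuting indices again, we may thus assume that $\xi_1\in\R^*$ and $(\xi_2,\xi_3)\neq0$. By (c), $\Lambda$ contains a complex $\partial_1$-orbit on which $\xi_2$, $\xi_3$ and $\xi_2^2-\xi_3^2$ are not constant. This orbit meets $\Omega$.
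\end{proof}

\subsection{Pulling in a neck.}

Let $Q$ be a two-holed torus with $\pi_1Q=\langle a,b,d\rangle$, based on the outer boundary $[a,b]d$. The loop $d$ reaches the inner boundary along an arc which avoids the handle $\langle a,b\rangle$. A flat $G$-bundle on $Q$, with frames at the two ends of this arc, is described by the holonomies $(A,B,D)$ of the loops and the holonomy $H$ of the arc. The group $\Mod(Q)$ acts on these quadruples, and it preserves $[A,B]D$ and $H^{-1}DH$. In the next statement $H_n$ need not be bounded.

\begin{proposition}\label{transport}
Suppose that $(A_n,B_n)$ converges to a Klein pair $(A_\infty,B_\infty)$, that $D_n\to I$ and $H_n^{-1}D_nH_n\to I$, and that all non-separating curves of $Q$ are loxodromic. Let $k\in G$. Along a subsequence, there are $\phi_n\in\Mod(Q)$ such that
$$\phi_n(A_n,B_n,D_n,H_n)\to(A_\infty,B_\infty,I,k).$$
\end{proposition}

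\begin{proof}
\emph{The bounded case.} Suppose that $H_n$ converges. Put $d'=b^{-1}db$. Then
$$[a,b]\,d=[ad'^{-1},\,d'bd'^{-1}]\,d' .$$
So the automorphism $(a,b,d)\mapsto(ad'^{-1},d'bd'^{-1},d')$ is induced by a mapping class of $Q$. After composing with a twist along the inner boundary, this class replaces $H$ by $B^{-1}H$. When $D\to I$, it does not change the limit of $(A,B)$.

A limit of the $\Mod(Q)$-orbits is a subset of $\mathcal K\times\{I\}\times G$. It is stable under $H\mapsto B^{-1}H$, and by Proposition \ref{mobile} under any change of the Klein pair. The traceless matrices generate $G$, so this limit is all of $\mathcal K\times\{I\}\times G$.

\smallskip\noindent\emph{The general case.} Changing the inner frame in the bounded case shows that $H_n$ can always be multiplied on the left by a sequence with any prescribed limit, while bringing the pair to $(A_\infty,B_\infty)$.

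The element $H_n^{-1}D_nH_n$ moves both $o$ and $H_n^{-1}o$ by $o(1)$. By convexity of displacement functions, the same holds uniformly on the segment $I_n$ which joins them. Fix a compact neighborhood $N$ of $(A_\infty,B_\infty)$. Call $q\in I_n$ \emph{reached} if some quadruple of the $n$-th orbit has $(A,B)\in N$ and $\mathrm{dist}(Hq,o)\leq1$. The endpoint $H_n^{-1}o$ is reached.

Choose a reached point $q_n$ whose distance to $o$ is within $1/2$ of the infimum, and a corresponding quadruple. Its entry $D$ has trace tending to $2$ and moves $Hq_n$ by $o(1)$, so $D\to I$. As $[A,B]D$ is invariant, $(A,B)$ converges to a Klein pair after extraction.

Suppose that $\mathrm{dist}(q_n,o)\geq1$ along a subsequence, and let $q_n'\in I_n$ be one unit closer to $o$. The points $Hq_n'$ are bounded. Multiplying $H$ on the left, we can make them converge to $o$. Then $q_n'$ is reached, a contradiction. So $\mathrm{dist}(q_n,o)<1$ for large $n$. The new $H$ is thus bounded, and the bounded case applies.
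\end{proof}

\section{Orbits of almost unitary characters.}\label{reduction}

Let $\mathcal L$ be the set of characters of the tuples
$$(\mathbf e_1,\mathbf e_2,\ I,B_2,\ \dots,\ I,B_g),\qquad B_m\in G.$$
The \emph{Klein character} $\rho_0\in\mathcal L$ is the one with all $B_m=I$.

\begin{proposition}\label{lagrangian}
Let $\rho_n\in\chi$ be totally loxodromic, with $u(\rho_n)\to0$. Every point of $\mathcal L$ is the limit of a subsequence of $\phi_n\rho_n$, for some $\phi_n\in\Mod(S)$.
\end{proposition}

\begin{proof}
We apply mapping classes and extract subsequences without further mention, and we work with flat $\PSL(2,\C)$-bundles.

Let $C$ be a multicurve. Choose a base point in each piece of $S\setminus C$. For each $c\in C$, choose an arc between base points which crosses $C$ once, at $c$. We say that the sequence is \emph{$C$-unitary} if, in suitable frames at the base points, its restriction to each piece converges to a representation in $\SO$. Let $H_{c,n}$ be the holonomy of the arc crossing $c$. If $H_{c,n}$ converges to an element of $\SO$, then $c$ can be removed from $C$. By Lemma \ref{pants}, we may start with a pants decomposition $C$.

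\smallskip\noindent\emph{Step 1: elliptic necks.} Suppose that the holonomy $D_n$ of some $c\in C$ has a non-trivial limit. It moves $o$ and $H_{c,n}o$ by $o(1)$, and its rotation angle stays away from zero. So both points are at distance $o(1)$ from its axis. Its translation length is positive and tends to zero. Twisting along $c$ replaces $H_{c,n}$ by $D_n^kH_{c,n}$, so we can arrange that $H_{c,n}o\to o$, and remove $c$. From now on, all the curves of $C$ have trivial limit holonomy.

\smallskip\noindent\emph{Step 2: finding a Klein handle.} The limit representation on a piece extends to the closed surface obtained by capping it off with discs. If this surface has genus at least two, Proposition \ref{kill} and a diagonal argument give a new curve with trivial limit holonomy, which we add to $C$. If it is a torus and the limit lifts to $\SU$, the limit takes values in a circle. Its orbit closure then contains a representation trivial on a non-separating curve, and we add this curve to $C$.

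The process stops, since $C$ has at most $3g-3$ curves. At the end each piece is either planar with trivial limit, or of genus one with a Klein handle in the limit. The second case occurs. Otherwise we could lift $\rho_n$ on each piece so that all boundary traces are close to $+2$, and these lifts would glue to a lift of $\rho_n$. We choose the frames so that all the limits take values in $V$.

\smallskip\noindent\emph{Step 3: removing the necks.} Let $Y$ be a piece containing a handle $T$ which is a Klein handle in the limit, and let $c$ be a boundary curve of $Y$. Let $Q\subset Y$ be a two-holed torus containing $T$, with inner boundary $c$. Its outer boundary may bound a disc. Put the base point of $Y$ on this outer boundary, and let the arcs meet $Q$ only in the arc of Proposition \ref{transport}.

That proposition makes $H_{c,n}\to1$ without changing the limit on any piece. We remove $c$, and the limits still take values in $V$. Repeating this until $C$ is empty, we obtain a sequence converging to a non-liftable representation $\Gamma\to V$.

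Such a representation is a pair of classes in $H^1(S,\Z/2)$ with non-zero cup product. The group $\mathrm{Sp}(2g,\Z/2)$ is transitive on these pairs, so we may assume that the limit is $\rho_0$. The sequence is now $\{a_2,\dots,a_g\}$-unitary, with the $b_m$ as crossing arcs. By Proposition \ref{transport}, their holonomies can be given arbitrary limits, one after the other.
\end{proof}

\section{Dynamics near the Klein character.}\label{local}

The aim of this section is the following statement.

\begin{proposition}\label{W}
There is an open set $W\subset M$ which meets $\mathcal L$ and has the following properties.
\begin{enumerate}
\item The orbit of every point of $W$ accumulates at $\rho_0$.
\item The images of $\mathcal L$ under mapping classes are dense in $W$.
\item Every invariant measurable set is null or conull in $W$.
\end{enumerate}
\end{proposition}

\subsection{Approximating affine maps.}

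The commutator map is a submersion at $(\mathbf e_1,\mathbf e_2)$, and its fiber there is a conjugacy class. Choose a holomorphic local section. It determines $(A_1,B_1)$ from the other generators, so that
$$v=(\log A_2,\log B_2,\dots,\log A_g,\log B_g)$$
is a chart of $M$ centered at $\rho_0$. Let $S'$ be the complement of the first handle, and let $\mathcal H=H^1(S',\C)$, with its real structure and its intersection form $\omega$. We write $v=\sum v_\alpha\otimes\mathbf e_\alpha$, so that the chart takes values in the symplectic space $\mathcal E=\mathcal H^3$. In this chart $\mathcal L$ is the linear subspace $\{\log A_m=0\}$.

Fix $v^0\in\mathcal L$ equal to $e^{i\pi/4}$ times a real vector, with its three components $v^0_\alpha$ non-zero. Let $\mathbb A=\mathcal E\rtimes\mathrm{Sp}(\mathcal H)^3$, a group of complex affine maps of $\mathcal E$.

\begin{lemma}\label{affine}
Let a compact subset of $\mathbb A$, a ball in $\mathcal E$ and $\eta>0$ be given. There is $r>0$ such that the following holds for all small enough $\epsilon>0$. In the coordinate $z$ defined by $v=\epsilon(v^0+rz)$, every map of the compact set is $\eta$-close on the ball, in the $C^1$ norm, to a mapping class.
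\end{lemma}

\begin{proof}
Let $\mathcal P$ be the set of local biholomorphisms of $\mathcal E$ which are locally uniform limits, as $\epsilon\to0$, of maps $v\mapsto\epsilon^{-1}\phi_\epsilon(\epsilon v)$ with $\phi_\epsilon\in\Mod(S^\circ)$. It is stable under composition and limits. Let $\mathfrak g$ be the set of real polynomials on $\mathcal E$ whose real-time Hamiltonian flows lie in $\mathcal P$. By the product formulas for sums and brackets of vector fields, $\mathfrak g$ is a real Lie algebra for the Poisson bracket. For a real $p\in\mathcal H$ we write $p_\alpha(v)=\omega(p,v_\alpha)$.

\smallskip\noindent\emph{Quartic Hamiltonians.} Put $m=\omega(v_2,v_3)$. The $\mathbf e_1$-component of $\log\prod_{i\geq2}[A_i,B_i]$ is $2m+O(|v|^3)$. By \eqref{trace}, $x=\tr A_1=2m+O(|v|^3)$. As in Proposition \ref{mobile}, $\tau_{a_1}^4$ conjugates $(A_1,B_1)$ by $\exp(x\mathbf e_1)$, up to $O(|v|^4)$. Conjugating back to the section, we find
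$$\tau_{a_1}^4(v)=v-2m\,[\mathbf e_1,v]+O(|v|^4).$$
Since $[\mathbf e_1,v]=2(v_2\otimes\mathbf e_3-v_3\otimes\mathbf e_2)$, the cubic term is a non-zero real multiple of the Hamiltonian field of $m^2$. Iterating $\lfloor t/\epsilon^2\rfloor$ times shows that $\omega(v_2,v_3)^2\in\mathfrak g$. The curves $b_1$ and $a_1b_1$ give the other two pairs of indices.

\smallskip\noindent\emph{Transvections.} Let $\gamma$ be a non-separating curve of $S'$, with dual class $p$. Let $c$ be a band sum of $\gamma$ with $a_1$, $b_1$ or $a_1b_1$, so that $\rho_0(c)=\pm\mathbf e_\alpha$. The class $\tau_c^4$ fixes $\rho_0$, and its derivative belongs to $\mathcal P$. The value of a tangent cocycle on $c^4$ is four times the $\mathbf e_\alpha$-component of its value on $c$. In our chart the cocycle vanishes on the first handle, so this component is $\pm v_\alpha(\gamma)$. The derivative is therefore the transvection $v_\alpha\mapsto v_\alpha\pm4\,\omega(p,v_\alpha)p$, and it fixes the other two components.

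The algebra $\mathfrak g$ is invariant under this unipotent map, hence under its logarithm, which is a multiple of the bracket with $p_\alpha^2$. So $\mathfrak g$ is a module over $\mathfrak{sp}(2g-2,\R)^3$.

\smallskip\noindent\emph{Brackets.} The function $\{p_2^2,\{p_2^2,m^2\}\}$ is a non-zero multiple of $p_2^2p_3^2$. By irreducibility, $\mathfrak g$ contains all products of a real quadratic form in $v_\alpha$ and one in $v_\beta$, for $\alpha\neq\beta$. Take real $q,q'$ with $\omega(q,q')=1$. Bracketing $q_\beta^2p_\alpha^2$ repeatedly with $q_\beta q'_\beta p_\alpha^2$ gives
$$h=q_\beta^2\,p_\alpha^2\,P(p_\alpha^2)\in\mathfrak g\qquad\text{for all }P\in\R[t].$$

For $p$ and $q$ outside hyperplanes, $q_\beta(v^0)\neq0$ and $p_\alpha(v^0)^2\notin\R$. The jet of $P$ at $p_\alpha(v^0)^2$ is then arbitrary. If $P$ vanishes there, the value at $v^0$ of the Hamiltonian field of $h$ is an arbitrary complex multiple of $p\otimes\mathbf e_\alpha$. If $P$ vanishes to second order, this field vanishes at $v^0$, and its linear part is an arbitrary complex multiple of the field of $p_\alpha^2$.

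Rescale around $v^0$ by a factor $r\to0$. The flows of the first fields at time $rt$ converge to translations, and those of the second at time $t$ converge to complex transvections. These one-parameter groups generate $\mathbb A$, because their Lie algebras span its Lie algebra. So every element of $\mathbb A$ is a limit, as $r\to0$, of rescaled elements of $\mathcal P$. We apply this to a finite net of the compact set, and Cauchy's estimates give the $C^1$ bound.
\end{proof}

Let $W_\epsilon=\{|z|<1\}$ and $W=\bigcup_{\epsilon<\epsilon_0}W_\epsilon$. This is a connected open set which meets $\mathcal L$. The three arguments below use Lemma \ref{affine} only for a compact set, a ball and an $\eta$ which depend on $g$ alone. We fix $r$ and $\epsilon_0$ accordingly.

\subsection{Topological dynamics.}

\begin{proof}[Proof of Proposition \ref{W}, parts 1 and 2]
An approximate translation sends any given point of $W_\epsilon$ into $\{|z|<1/4\}$. This set is contained in $W_{\theta\epsilon}$, for some $\theta<1$ independent of $\epsilon$. Iterating proves part 1.

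For part 2 we use the blender mechanism of Bonatti and D\'iaz \cite{BD}. Write $z=(z',z'')$, with $\mathcal L=\{z'=0\}$. The map $(z',z'')\mapsto(3z',z''/3)$ belongs to $\mathbb A$. Any open subset of $W_\epsilon$ contains the graph of a $1$-Lipschitz map over a ball of some radius $s<1$ in the variable $z'$.

Compose the linear map with the translation which takes the image of the center of the graph to $0$, and approximate the result by a mapping class. The image of the graph contains a $1$-Lipschitz graph over a ball of radius $2s$, whose center is $\eta$-close to $0$. We repeat until the radius exceeds $1/2$. The graph then meets $\mathcal L$.
\end{proof}

\subsection{A criterion for ergodicity.}

We show that invariant functions have Sobolev regularity, by following the action on covectors. This strategy is borrowed from DeWitt and Dolgopyat \cite{DD}.

\begin{proof}[Proof of Proposition \ref{W}, part 3]
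Since $W$ is connected, it is enough to treat one $W_\epsilon$. Identify $\mathcal E$ with $\R^d$, using the real and imaginary parts of the standard coordinates. The cube $\Pi=[-2,2)^d$ is a fundamental domain of $4\Z^d$. Let $0\leq\psi\leq1$ be smooth, equal to $1$ near $2\Pi$ and supported in $3\Pi$. The constants $c,C$ below depend only on $d$.

Let $f$ be the indicator function of an invariant set, in the coordinate $z$, and put
$$a_k=\int_{2^k\leq|\zeta|<2^{k+1}}|\widehat{\psi f}(\zeta)|^2d\zeta\qquad(k\geq0).$$
If $2^{3k/2}a_k$ is bounded, then $\psi f\in H^{2/3}$. Its restrictions to almost all lines parallel to the axes are then continuous, so $f$ is constant almost everywhere on $\Pi\supset W_\epsilon$. We assume that $2^{3k/2}a_k$ is unbounded and seek a contradiction.

\smallskip\noindent\emph{An invariant measure on covectors.} Since $a_k\to0$, for each $l$ there is an index $k=k(l)$ which maximizes $2^{\frac32\min(k,l)}a_k$. As $l\to\infty$ we have $k\to\infty$ and $2^{3k/2}a_k\to\infty$. Moreover
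\begin{equation}\label{bands}
a_{k+j}\leq\max(1,2^{-3j/2})\,a_k\qquad(j\geq-k).
\end{equation}
Put $\hbar=2^{-k}$. By \eqref{bands}, the functions $a_k^{-1/2}f$ are microlocally bounded in $L^2$, at scale $\hbar$ and away from the zero section, over $2\Pi$. Using invariance under approximate translations, the same holds over $4\Pi$. Their full $L^2$ norms are $o(\hbar^{-1})$, so errors of order $\hbar^\infty$ are negligible.

A subsequence therefore has a semiclassical measure $\nu$, a positive Radon measure on the non-zero covectors over the interior of $4\Pi$ (see \cite[Chapter 5]{Zwo}). By the change of variables formula for pseudodifferential operators, $\nu$ is invariant under the cotangent lifts of mapping classes. The normalization and \eqref{bands} give, for $N\geq2$,
\begin{equation}\label{mass}
\nu\big(\mathrm{supp}\,\psi\times\{1\leq|\zeta|\leq2\}\big)\geq1,\qquad
\nu\big(2\Pi\times\{c\leq|\zeta|\leq CN\}\big)\leq C'\log N,
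\end{equation}
where $C'$ depends only on $c$ and $C$.

\smallskip\noindent\emph{Spreading the measure.} Consider the maps $\mathfrak n(z)=\omega(p,z_\alpha)\,p\otimes\mathbf e_\alpha$, for $p$ in the standard basis. They have square zero and preserve $4\Z^d$, and their images span $\mathcal E$. So for one of them the set
$$\Theta=\mathrm{supp}\,\psi\times\{1\leq|\zeta|\leq2,\ |\zeta\circ\mathfrak n|\geq c\}$$
has $\nu(\Theta)\geq c$. Let $L=1+\mathfrak n$. For $1\leq n\leq N$, cut $\Theta$ into pieces according to the vector $\lambda\in4\Z^d$ such that $L^nz-\lambda\in\Pi$. On each piece, apply the cotangent lift of a mapping class which is $\eta$-close to $z\mapsto L^nz-\lambda$, where $\eta$ is small in terms of $N$. The image covector is close to $\zeta-n\,\zeta\circ\mathfrak n$, so all the images lie in the second set of \eqref{mass}.

We claim that a point $(z^*,\zeta^*)$ is hit at most $C$ times in total. First, $\zeta^*\circ\mathfrak n$ is close to $\zeta\circ\mathfrak n$, so has norm at least $c/2$, and $\zeta^*+n\,\zeta^*\circ\mathfrak n$ is close to $\zeta$, so is bounded. This leaves at most $C$ values of $n$. Next, $L^{-n}(z^*+\lambda)$ is close to $z\in3\Pi$. As $L$ preserves the lattice, this leaves at most $C$ values of $\lambda$ for each $n$. Finally, each mapping class is injective.

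By invariance of $\nu$ we get $cN\leq C\log N$. This is false for a large $N$ depending only on $d$.
\end{proof}

\section{Invariant open sets.}\label{open}

\begin{proposition}\label{dense}
On every non-empty invariant open set $U\subset M$, the infimum of $u$ is zero.
\end{proposition}

For a curve $a$, let $\mathrm{Ell}_a=\{\tr a\in(-2,2)\}$. This set locally separates $M$, so none of its non-empty open subsets lies in a complex hypersurface. We first prove the proposition when $U$ meets $\mathrm{Ell}_a$ for a non-separating curve $a$. We then show that this is always the case.

\subsection{Open sets containing an elliptic curve.}

Let $N_a$ be the set of points of $\mathrm{Ell}_a$ whose whole twist orbit along $a$ lies in $\overline U$. It is closed in $\mathrm{Ell}_a$. We have the following principle.

\begin{itemize}
\item[$(*)$] If a holomorphic disc contained in $\overline U$ passes through $\rho\in\mathrm{Ell}_a$, and $\tr a$ is not constant on it, then $\rho\in N_a$.
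\end{itemize}

\noindent Indeed, $\rho$ is a limit of points of the disc where $a$ is an irrational rotation. These are limits of points where $a$ is loxodromic, and Lemma \ref{cyclic} applies. In particular $U\cap\mathrm{Ell}_a\subset N_a$.

\begin{lemma}\label{boundary}
Let $\rho\in N_a$, and let $T$ be a handle containing $a$ whose boundary trace is not real. Then $N_a$ contains the twist orbit of $\rho$ along $\partial T$.
\end{lemma}

\begin{proof}
Let $a,b$ generate $\pi_1T$. Let $x,y,z$ be the traces of $a,b,ab$, and put $\kappa=x^2+y^2+z^2-xyz=\tr\partial T+2$. Denote Hamiltonian fields by $X_x,X_y,X_\kappa$. We normalize the symplectic form so that $X_xy=\Delta:=2z-xy$ (see \cite[\S1.5]{Gol06}). Then
$$\Delta^2=x^2y^2-4x^2-4y^2+4\kappa .$$
On the twist orbit along $a$ we have $y=\alpha w+\beta/w$, with $\alpha\beta=(x^2-\kappa)/(x^2-4)\neq0$. Twists along $a$ and $\partial T$ commute, so we may assume that $y(\rho)=1$.

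On the real submanifold $\mathcal R=\{x,y\in(-2,2),\ \kappa\notin\R\}$, the function $\Delta^2$ is not real. By $(*)$, $N_a\cap\mathcal R=N_b\cap\mathcal R$. This set is therefore invariant under the real local flows of $Y_1=X_x/\Delta$ and $Y_2=X_y/\Delta$, which are tangent to $\mathcal R$. Viewing $\Delta$ as a function of $(x,y,\kappa)$, one computes
$$[Y_1,Y_2]=\frac{2}{\Delta^3}X_\kappa,\qquad [Y_1,[Y_1,Y_2]]=\frac{3y(4-x^2)}{\Delta^2}\cdot\frac{2}{\Delta^3}X_\kappa .$$
The two coefficients are constant along the flow of $X_\kappa$, and at $\rho$ they are independent over $\R$. By the orbit theorem, $N_a$ contains the complex $X_\kappa$-orbit of $\rho$.
\end{proof}

Suppose now that $U$ meets $\mathrm{Ell}_a$, with $a=a_1$. Choose a unitary character $\sigma\in M$ on which $\tr a$ takes a value attained on $U\cap\mathrm{Ell}_a$. A tuple $(A_1,I,\mathbf e_1,\mathbf e_2,I,\dots,I)$ will do. We build a pants decomposition $d_0=a,d_1,\dots,d_{3g-4}$ as follows. Take first $a_1,\dots,a_g$. In the resulting sphere, take the nested curves surrounding the first $2,3,\dots,2g-2$ of the holes which do not come from $a$.

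Fix $\eta>0$. We claim that for each $j$ there is a non-empty open subset $O_j$ of $\mathrm{Ell}_a$, contained in $N_a$, on which the traces of $d_0,\dots,d_j$ are $\eta$-close to those of $\sigma$. This is clear for $j=0$.

The component of $S\setminus(d_0\cup\dots\cup d_j)$ which contains $d_{j+1}$ touches both sides of $a$. Join these two sides, inside that component, by a simple arc which crosses $d_{j+1}$ essentially. Together with $a$, this arc spans a handle $T$. Its boundary crosses $d_{j+1}$ and is disjoint from $d_0,\dots,d_j$.

The functions $\tr a$ and $\tr\partial T$ are independent, so $\tr\partial T$ is not real on a dense open subset of $O_j$. By Lemma \ref{boundary}, the union of the twist orbits of this subset along $\partial T$ is an open subset of $\mathrm{Ell}_a$ contained in $N_a$. These twists preserve the traces of $d_0,\dots,d_j$. By Lemma \ref{laurent} at a generic point, $\tr d_{j+1}$ takes a dense set of values on this union. This provides $O_{j+1}$ and proves the claim.

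Thus $u$ takes arbitrarily small values on $\overline U$. By upper semicontinuity, it does so on $U$.

\subsection{Every open set contains an elliptic curve.}

We use three known results on the harmonic maps attached to the points of $M$.

\begin{itemize}
\item[(H1)] If $X$ minimizes $E(\cdot,\rho)$ and the minimum is positive, the harmonic map is a conformal branched immersion of least area \cite{SU,SY}. In a $3$-manifold, such a map has no true branch point: near a branch point it has the form $h(z^m)$ in a holomorphic coordinate $z$, with $m\geq2$ and $h$ conformal \cite{Oss,Gul,MiW}.
\item[(H2)] The function $E(\cdot,\rho)$ is plurisubharmonic on Teichm\"uller space \cite{Tol,Tos}. Its differential is a fixed non-zero multiple of the Hopf differential.
\item[(H3)] For fixed $X$, the space $M$ is homeomorphic to a connected complex manifold of Higgs bundles, on which the Hopf differential is a surjective holomorphic map to the quadratic differentials of $X$ \cite{Hit,Don}.
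\end{itemize}

Suppose, for a contradiction, that $U$ meets $\mathrm{Ell}_a$ for no non-separating curve $a$.

\smallskip\noindent\emph{Step 1: there are no short curves.} By Montel's theorem, the traces of the non-separating curves form a normal family on $U$. Suppose that a separating curve $c$ is elliptic at a point of $U$, and let $d$ be a non-separating curve crossing it. The traces of the curves $\tau_c^nd$, $n\in\Z$, are bounded at this point. By Lemma \ref{laurent} they are unbounded at points arbitrarily close to it, which contradicts normality. So the traces of all curves omit $(-2,2)$ on $U$. Being open maps, they omit $[-2,2]$.

Fix a coordinate ball $B\subset U$ with center $\rho$. The complex length $\lambda_c$ of a curve is a holomorphic function on $B$ with positive real part $\ell_c$. On a smaller ball, Harnack's inequality bounds the $C^1$ norm of its Hamiltonian field by $C\ell_c(\rho)$. The flow of this field in imaginary time is non-trivial, and it is periodic with a period independent of $c$. A non-constant periodic orbit of an $L$-Lipschitz field has period at least $2\pi/L$ \cite{Yor}. Hence there is $\ell_0>0$ such that $\ell_c(\rho)\geq\ell_0$ for all curves $c$.

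\smallskip\noindent\emph{Step 2: a compact family of least area surfaces.} Let $\mathcal F$ be the set of locally uniform limits $\psi:B\to M$ of mapping classes. These maps are symplectic, hence open. For $\psi\in\mathcal F$, all curves have length at least $\ell_0$ for $\psi(\rho)$, and $E(X,\psi(\rho))\geq e(\rho)$ for all $X$.

A sequence $(\psi_n,X_n)$ with $E(X_n,\psi_n(\rho))$ bounded subconverges modulo the diagonal action of $\Mod(S^\circ)$. Indeed, an essential annulus of modulus $m$ carries an energy at least a constant times $m\ell_0^2$. So the $X_n$ are uniformly thick, and we may assume that they converge. By properness of the energy, $\psi_n(\rho)$ is bounded. The traces of finitely many curves generate the coordinate ring of $M$ \cite{GX}, so $\psi_n$ subconverges by Montel's theorem. Therefore
$$\mathcal M=\{(\psi,X)\mid\psi\in\mathcal F,\ E(X,\psi(\rho))=e(\rho)\}$$
is non-empty and compact modulo mapping classes, and $e(\rho)>0$.

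\smallskip\noindent\emph{Step 3: moving a branch point.} Let $(\psi,X)\in\mathcal M$, and let $f$ be the harmonic map. The bundle $f^*T\HH$ descends to $S$, and its second Stiefel--Whitney class is the obstruction to lifting $\psi(\rho)$. If $f$ were an immersion, this bundle would be $TS\oplus\R$, whose class vanishes. So $f$ has a branch point $p$, near which $f=h(z^m)$ by (H1).

In a small disc around $p$, replace the branched covering $z^m$ by $z^m+tz^{m-2}$, and reglue along the boundary. For small $t\in\C$ this gives a holomorphic family of Riemann surfaces $X_t$, with conformal equivariant maps of the same area as $f$. So $(\psi,X_t)\in\mathcal M$. The derivative of the gluing map at $t=0$ is a non-zero multiple of the vector field $z^{-1}\partial_z$. Hence the tangent vector to the family pairs with a quadratic differential $q$ as a non-zero multiple of $q(p)$.

\smallskip\noindent\emph{Step 4: the maximum principle.} Let $(\sigma_k)_{k\geq1}$ be dense in $B$. Put $\mathcal M_0=\mathcal M$, and let $\mathcal M_k$ be the subset of $\mathcal M_{k-1}$ where the continuous invariant function $E(X,\psi(\sigma_k))$ is maximal. By compactness, there is a pair $(\psi,X)$ in all the $\mathcal M_k$. Consider the disc $(\psi,X_t)$ of Step 3. If it lies in $\mathcal M_{k-1}$, then by (H2) and the maximum principle it lies in $\mathcal M_k$.

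It follows that $E(X_t,\sigma)$ is independent of $t$ for every $\sigma$ in the open set $\psi(B)$. Differentiating at $t=0$, we find that the Hopf differentials of all these characters vanish at $p$. This contradicts (H3), since some quadratic differential does not vanish at $p$. The proof of Proposition \ref{dense} is complete. \qed

\section{Proof of the main theorems.}

Let $\mathcal O\subset\chi$ be the union of the images of $W$ under mapping classes. By Proposition \ref{W}(1) and upper semicontinuity, $e=u=0$ on $\mathcal O$.

There is $\delta_1>0$ such that every totally loxodromic character with $u<\delta_1$ lies in $\mathcal O$. Otherwise there would be totally loxodromic characters $\rho_n\notin\mathcal O$ with $u(\rho_n)\to0$. By Proposition \ref{lagrangian}, their orbits would accumulate at a point of $\mathcal L\cap W$, which is absurd since $\mathcal O$ is open and invariant. By Lemma \ref{pants}, we can choose $\delta\leq\delta_1$ such that $e<\delta$ implies $u<\delta_1$.

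By Proposition \ref{dense}, the open set $\{u<\delta_1\}$ is dense. Totally loxodromic characters are dense in it, so $\mathcal O$ is dense in $\chi$.

\begin{proof}[Proof of Theorem \ref{main}]
Condition 1 implies condition 2. Each of the conditions 2 to 5 implies that $\rho\in\mathcal O$. Conversely, let $\rho\in\mathcal O$ be totally loxodromic. Then $e(\rho)=u(\rho)=0$, which gives conditions 3 to 5. Proposition \ref{lagrangian}, applied to the constant sequence, shows that the orbit closure of $\rho$ contains $\mathcal L$. By Proposition \ref{W}(2) it contains $W$, hence $\overline{\mathcal O}=\chi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ergodic}]
The open set $\{e<\delta\}$ contains $\mathcal O$, and the difference is null because it contains no totally loxodromic character. By Proposition \ref{W}(3), the action on $\mathcal O$ is ergodic. It is therefore ergodic on $\chi$ exactly when $\mathcal O$ has full measure, that is, when $e=0$ almost everywhere.
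\end{proof}

\section{Open problems.}

\begin{enumerate}
\item Give an explicit value of $\delta$. Can it be chosen independently of the genus?
\item Find the analogue of Theorem \ref{main} in the liftable component. There the proof of Proposition \ref{lagrangian} need not produce a Klein handle, and the characters close to representations in $\mathrm{Aff}(\C)$ require another mechanism.
\item Describe the orbit closures of the characters of zero energy which are not totally loxodromic.
\end{enumerate}

The obstacle to removing the energy from Theorem \ref{main} is that a sequence minimizing the energy along a single orbit may converge to a nodal surface, or to a surface with false branch points. In Section \ref{open} these limits are ruled out by normality, which is available on an open set but not along one orbit. By Theorem \ref{ergodic}, the following statement would imply ergodicity on all of $\chi$.

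\begin{conjecture}
Every totally loxodromic character in $\chi$ has zero energy.
\end{conjecture}

\end{document}
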